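# Counting Small Subgraphs of Planar Graphs in $2^{O(\sqrt k)}n^{O(1)}$ Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The Directed $k$-Path problem asks whether a digraph contains a simple directed path on $k$ vertices. On planar graphs, its undirected and unweighted version has long been solvable in $2^{O(\sqrt k)}n^{O(1)}$ time. With directions, with weights, or when the paths have to be counted, the best known algorithms carry an additional polylogarithmic factor in the exponent [Fomin et al., FOCS'16; Nederlof, STOC'20].

We remove this factor. We give a deterministic $2^{O(\sqrt k)}n^{O(1)}$-time algorithm that counts the directed $k$-paths of a planar digraph, and one that finds such a path of minimum weight. The same bound holds for counting cycles, matchings, independent sets, and connected induced subgraphs of size $k$. As a consequence, self-avoiding walks of length $n$ on the square lattice can be counted in $2^{O(\sqrt n)}$ time, which improves on the $2^{O(\sqrt{n\log n})}$ bound of Zbarsky.

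## 1 Introduction

Questions about a large network often concern only a small piece of it, such as a route with a prescribed number of stops, a cheap connected group of sites, or a recurring motif. A basic question of this kind is **Directed $k$-Path**: given an $n$-vertex digraph and an integer $k$, decide whether there is a simple directed path on $k$ vertices. The *weighted* version asks for such a path of minimum weight, and the *counting* version asks for the number of such paths.

In planar graphs, any fixed pattern can be detected and counted in linear time [9], and one expects a dependency on $k$ that is exponential only in $\sqrt k$. For undirected paths this is well understood. Large tree-width forces a long path [6], and small tree-width allows dynamic programming on sphere-cut decompositions [8]. Together, these facts give $2^{O(\sqrt k)}n^{O(1)}$ time. The first fact fails for digraphs [7], and it is of no help for optimizing or counting.

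Fomin, Lokshtanov, Marx, Pilipczuk, and Pilipczuk [10] broke this barrier with a randomized $2^{O(\sqrt k\log^2k)}n^{O(1)}$-time algorithm for directed and weighted paths, among other connected patterns. Nederlof [16] gave deterministic $2^{\tilde O(\sqrt k)}n^{O(1)}$-time algorithms that also count, and that handle matchings and independent sets. Here $\tilde O$ hides powers of $\log k$. Recently, Marx, Pilipczuk, and Pilipczuk [14] obtained exponents $\tilde O(\sqrt k)$ in minor-free graphs, and Bentert, Fomin, and Golovach [2] obtained subcubic dependency on $n$ for weighted planar problems. To the best of our knowledge, it has remained open whether the logarithmic factors can be avoided, even for deciding Directed $k$-Path.

For counting, the question was open even in the square lattice. The fastest known algorithm for counting self-avoiding walks with $n$ steps, due to Zbarsky [20], takes $2^{O(\sqrt{n\log n})}$ time. A clean square root was known when the parameter is the size of the whole graph; see, e.g., [4].

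**Motivations and contributions.** Our starting point is the c-planarity test of Da Lozzo, Eppstein, Goodrich, and Gupta [5], which is in the tradition of [8]. It splits the plane recursively along closed curves. For each region it records only a non-crossing partition, which tells how a partial solution connects the vertices on the boundary. That algorithm needs curves that are short in the input graph.

We apply the same scheme to curves that may meet arbitrarily many vertices. We represent the vertices by squares with disjoint interiors, and use rectangles as regions. A segment can meet many squares only if most of them are tiny, and a random segment is unlikely to meet a given tiny square. Hence every rectangle can be cut so that the vertices of the solution on the cut form one of $2^{O(\sqrt k)}$ sets known in advance. This leads to the following.

**Theorem 1.** *Given an $n$-vertex planar digraph and an integer $k$, the number of simple directed paths on $k$ vertices can be computed deterministically in $2^{O(\sqrt k)}n^{O(1)}$ time. If the arcs have $b$-bit integer weights, such a path of minimum or maximum weight can be found in $2^{O(\sqrt k)}(nb)^{O(1)}$ time. Both statements also hold for directed cycles on exactly $k$ vertices.*

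Several ingredients have predecessors. Geometric representations were used to find separators in [15, 19]. Charging the objects that cross a separator according to their size removes a logarithmic factor for Euclidean TSP in [3]; see also [11]. Multiple counting caused by several good cuts is canceled by inclusion–exclusion in [16, 20]. Our squares come from a theorem of Schramm [18].

An exponent $o(\sqrt k)$ in Theorem 1 would contradict the Exponential Time Hypothesis, already for $k=n$. We do not claim optimality, since refutations of that hypothesis have recently been announced (see the discussion in [1]). None of our results depends on it.

In Section 2, we define a general counting problem and prove the properties of the cuts. In Section 3, we solve the problem for graphs represented by squares. In Section 4, we extend the algorithm to all planar graphs and prove Theorem 1. Further implications are given in Section 5.

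## 2 Definitions and Preliminaries

**Graphs.** Graphs are simple. A digraph has no loops or parallel arcs, but it may have opposite arcs. It is *planar* if its underlying simple graph is. Logarithms are in base 2.

**Partitions.** A partition of a cyclically ordered set $Y$ is *non-crossing* if there are no four elements $u,v,u',v'$, in this cyclic order, with $u,u'$ in one part and $v,v'$ in another. There are at most $4^{|Y|}$ such partitions.

We use two operations from [5]. The *generalized union* $\pi'\uplus\pi''$ of partitions of $Y'$ and $Y''$ is the partition of $Y'\cup Y''$ obtained by repeatedly uniting parts that intersect. The *projection* $\pi|_Y$ is obtained by intersecting every part of $\pi$ with $Y$ and dropping empty sets.

**Patterns.** A *scheme of order* $\mu\ge2$ on a graph $G$ consists of the following data.

- Each vertex $v$ has a commutative monoid $(M_v,+,0)$ with at most $\mu$ elements, given by its table, and a function $\varphi_v:M_v\to\mathbb Z$.
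- Each edge $uv$ has a list of at most $\mu$ *modes*. A mode contributes an element of $M_u$ to $u$ and an element of $M_v$ to $v$. It also has an integer weight, and it is either *solid* or *dashed*.

We write $b$ for the maximum bit length of these integers.

A *pattern* $H$ is a subgraph of $G$, possibly with isolated vertices, together with a mode for each of its edges. The *load* $s_H(v)\in M_v$ of a vertex $v$ of $H$ is the sum of the elements contributed to $v$. The *weight* of $H$ is the product of the weights of its modes and of the values $\varphi_v(s_H(v))$ over $v\in V(H)$. The *clusters* of $H$ are the connected components of the graph formed by $V(H)$ and the solid edges. We want to compute
$$Z(k,m,c)=\text{the total weight of the patterns with $k$ vertices, $m$ edges, and $c$ clusters.}$$

In the *cost version*, the modes and the functions $\varphi_v$ take values in $\mathbb Z\cup\{\infty\}$. The cost of a pattern is the sum of these values, rather than their product. We then seek a cheapest pattern with $k$ vertices, $m$ edges, and $c$ clusters.

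**Square representations.** A *square representation* of $G$ assigns to each vertex $v$ a closed axis-parallel square $Q_v$ of side length $r_v>0$, and to each edge $e=uv$ a *contact point* $z_e\in Q_u\cap Q_v$. We require that:

1. the squares have pairwise disjoint interiors;
2. $z_e$ lies in no square other than $Q_u$ and $Q_v$; and
3. all coordinates are rational.

Squares of non-adjacent vertices may touch. Every point lies in at most four squares, and distinct edges have distinct contact points. For a set $A\subseteq\mathbb R^2$, let $N(A)$ be the set of vertices whose squares meet $A$.

**Walls, fences, and boxes.** Fix a square representation. An abscissa or ordinate is *marked* if it belongs to a corner of a square or to a contact point. The marked abscissae split the $x$-axis into open intervals, two of them unbounded. We choose one vertical line through each interval, and we choose horizontal lines in the same way. These lines are the *walls*.

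A *fence* is the closed segment of a wall between two distinct perpendicular walls. The *span* $|\sigma|$ of a vertical fence $\sigma$ is the difference between the largest and the smallest marked ordinate in its range. The span may be zero. The span of a horizontal fence is defined symmetrically.

A *box* is a closed rectangle whose four sides are fences. Its *width* and *height* are the spans of its horizontal and vertical sides, respectively. A *cut* of a box is a fence that splits it into two boxes. A box without cuts is *atomic*; equivalently, its width and height are both zero. The numbers of fences and boxes are polynomial in $n$.

### 2.1 Relationship between Square Sizes and Cuts

Let $t=\lceil\sqrt k\,\rceil$. For a fence $\sigma$ and a vertex $v$, define
$$p_\sigma(v)=\min\{1,\;t\,r_v/|\sigma|\},$$
with $p_\sigma(v)=1$ if $|\sigma|=0$. A set $X$ of vertices is *light on* $\sigma$ if
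$$\prod_{v\in X\cap N(\sigma)}p_\sigma(v)\;\ge\;2^{-t}.$$

**Lemma 2.** *At most $2^{3t+3}$ subsets of $N(\sigma)$ are light on $\sigma$, and each of them has at most $3t+3$ elements. They can be listed in polynomial time per set.*

*Proof.* Assume that $\sigma$ is vertical. Its abscissa is unmarked, so it lies in the interior of the $x$-range of each square that meets $\sigma$. Thus the $y$-ranges of these squares have disjoint interiors.

The two ends of $\sigma$ have unmarked ordinates, so at most two of these ranges contain an end of $\sigma$. The others lie within the range of $\sigma$ and have marked endpoints, so their total length is at most $|\sigma|$. Hence $\sum_{v\in N(\sigma)}p_\sigma(v)\le t+2$, and
$$\sum_{Y\subseteq N(\sigma)}\ \prod_{v\in Y}p_\sigma(v)=\prod_{v\in N(\sigma)}\bigl(1+p_\sigma(v)\bigr)\le e^{t+2}.$$
Each light set contributes at least $2^{-t}$ to the left-hand side. So there are at most $2^te^{t+2}\le2^{3t+3}$ light sets.

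Every subset of a light set is light. This gives the bound on the size, and it allows us to list the light sets by adding one vertex at a time. ∎

**Lemma 3.** *If $X$ is light on $\sigma$, then it is light on every fence $\sigma'\subseteq\sigma$.*

*Proof.* We have $N(\sigma')\subseteq N(\sigma)$. Also $|\sigma'|\le|\sigma|$, so $p_\sigma(v)\le p_{\sigma'}(v)\le1$ for every $v$. ∎

The *main direction* of a non-atomic box is vertical if its width is at least its height, and horizontal otherwise.

**Lemma 4.** *Let $B$ be a non-atomic box and let $X$ be a set of at most $k$ vertices. Then $X$ is light on some cut of $B$ in the main direction.*

*Proof.* Let $B$ have width $w$ and height $h$. By symmetry, assume $w\ge h$. Then $w>0$, so $B$ has a vertical cut. All vertical cuts have span $h$, and hence they define the same function $p=p_\sigma$. If $h=0$, then $p\equiv1$ and any of them will do.

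Otherwise, choose $\xi$ uniformly between the smallest and the largest marked abscissa in $B$. Almost surely $\xi$ is unmarked. Let $\sigma$ be the cut of $B$ on the wall that lies in the same open interval as $\xi$. If $v\in N(\sigma)$, then $\xi$ is in the $x$-range of $Q_v$. So this event has probability at most $r_v/w\le r_v/h$.

If $p(v)<1$, then $r_v/h=p(v)/t$. Since $x\log(1/x)<1$ for $0<x<1$, we get
$$\mathbb E\Bigl[\sum_{v\in X\cap N(\sigma)}\log\frac1{p(v)}\Bigr]\le\sum_{v\in X,\ p(v)<1}\frac{p(v)}t\log\frac1{p(v)}\le\frac kt\le t.$$
For some cut the sum is therefore at most $t$, and $X$ is light on that cut. ∎

The cut in Lemma 4 need not be balanced. However many cuts are made, a box has only four sides, and by Lemma 3 a side stays light when it is shortened.

## 3 A Dynamic-Programming Algorithm for Square Representations

In this section, $G$ is given together with a square representation and a scheme of order $\mu$. We first describe the information kept for each box and how it is merged. We then derive a recurrence that counts every pattern exactly once.

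**Basic operations.** Let $B$ be a box with boundary $\partial B$. Since walls avoid marked coordinates, $\partial B$ meets the interior of every square that it meets. For each $v\in N(\partial B)$, fix an *anchor* in $\partial B\cap\operatorname{int}Q_v$. The anchors are distinct, and they order $N(\partial B)$ cyclically.

**Definition 5.** A *partial pattern in $B$* is a pattern $H$ such that $V(H)\subseteq N(B)$ and the contact points of all its edges lie in $B$. Let $Y=V(H)\cap N(\partial B)$. The other vertices of $H$ are *inner*.

(a) The *weight of $H$ in $B$* is the product of the weights of its modes and of the values $\varphi_v(s_H(v))$ over its inner vertices.

(b) The *signature* of $H$ is the tuple $(Y,s,\pi,i,j,l)$. Here $s$ gives the loads on $Y$, and $\pi$ is the partition of $Y$ by clusters. The numbers $i$, $j$, and $l$ count the vertices of $H$, its edges, and its clusters disjoint from $Y$.

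(c) $H$ is *admissible* if it has at most $k$ vertices and $V(H)$ is light on each side of $B$.

The square of an inner vertex lies in the interior of $B$. So do the contact points of all edges of $G$ at that vertex.

A tuple $(Y,s,\pi,i,j,l)$ is an *admissible signature* of $B$ if the set $Y\subseteq N(\partial B)$ is light on each side of $B$, $s(v)\in M_v$ for all $v\in Y$, $\pi$ is a non-crossing partition of $Y$, $0\le i,l\le k$, and $0\le j\le k^2$.

**Lemma 6.** *A partial pattern is admissible if and only if its signature is. Each box has $\mu^{O(\sqrt k)}$ admissible signatures, and they can be listed in polynomial time per signature.*

*Proof.* For the first claim, we only need to show that the partition $\pi$ of a partial pattern $H$ is always non-crossing. For each vertex $v$ of $H$, pick a point in $\operatorname{int}Q_v\cap\operatorname{int}B$. Join it by straight segments to the contact points of the solid edges of $H$ at $v$, and to the anchor of $v$ if $v\in Y$.

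By convexity, these segments lie in $B$. Apart from the contact points, they also lie in $\operatorname{int}Q_v$. Thus the clusters of $H$ give pairwise disjoint path-connected subsets of $B$, each containing the anchors of its vertices. Two disjoint curves in a disk cannot join interleaved pairs of boundary points, so $\pi$ is non-crossing.

The set $Y$ is the union of four light sets, one for each side. By Lemma 2, there are at most $2^{12t+12}$ choices for $Y$, and $|Y|\le12t+12$. Given $Y$, there are at most $(4\mu)^{|Y|}$ choices for $s$ and $\pi$, and $k^{O(1)}$ choices for the three counters. All these choices can be enumerated directly. ∎

Let a cut $\sigma$ split $B$ into boxes $B'$ and $B''$. Signatures $\alpha'=(Y',s',\pi',i',j',l')$ of $B'$ and $\alpha''=(Y'',s'',\pi'',i'',j'',l'')$ of $B''$ are *compatible* if $Y'\cap N(\sigma)=Y''\cap N(\sigma)$. In this case, let
$$Y^*=Y'\cup Y'',\qquad s^*=s'+s'',\qquad \pi^*=\pi'\uplus\pi'',\qquad Y=Y^*\cap N(\partial B),$$
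where a missing load is read as $0$. Let $l^*$ be the number of parts of $\pi^*$ that are disjoint from $Y$. The *merge* of $\alpha'$ and $\alpha''$ is
$$\bigl(Y,\ s^*|_Y,\ \pi^*|_Y,\ i'+i''-|Y'\cap Y''|,\ j'+j'',\ l'+l''+l^*\bigr),$$
and its *factor* is $\prod_{v\in Y^*\setminus Y}\varphi_v(s^*(v))$.

**Lemma 7.** *The map $(H',H'')\mapsto H=H'\cup H''$ is a bijection from the pairs of partial patterns in $B'$ and $B''$ with compatible signatures to the partial patterns in $B$. The signature of $H$ is the merge of the two signatures. Its weight in $B$ is the product of the two weights and of the factor of the merge.*

*Proof.* We have $N(B')\cup N(B'')=N(B)$ and, by convexity, $N(B')\cap N(B'')=N(\sigma)$. Every contact point in $B$ lies in exactly one of $B'$ and $B''$.

Given $H$, let $H'$ consist of its vertices in $N(B')$ and its edges with contact point in $B'$, and define $H''$ likewise. These are partial patterns with compatible signatures, and this operation is inverse to taking the union.

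The patterns $H'$ and $H''$ share no edge, and their common vertices are those of $Y'\cap Y''$. Hence loads add up, and the numbers of vertices and edges are as stated. The clusters of $H$ that meet $Y^*$ correspond to the parts of $\pi^*$. Every other cluster of $H$ is a cluster of $H'$ or $H''$ consisting of inner vertices.

Finally, the inner vertices of $H$ are the inner vertices of $H'$, those of $H''$, and the vertices of $Y^*\setminus Y$. Vertices of the first two kinds keep their loads. This gives the signature and the weight. ∎

A *table* for a box assigns an integer to each of its admissible signatures. Given tables $F'$ for $B'$ and $F''$ for $B''$, we define a table $F'*_\sigma F''$ for $B$. Its entry at $\alpha$ is the sum of
$$F'(\alpha')\cdot F''(\alpha'')\cdot(\text{factor of the merge})$$
over all compatible admissible $\alpha',\alpha''$ whose merge is $\alpha$. By Lemma 6, this table can be computed with $\mu^{O(\sqrt k)}n^{O(1)}$ operations.

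**Algorithm.** For each box $B$ and each direction $d\in\{\text{vertical},\text{horizontal}\}$, we define the following tables.

- $A_B(\alpha)$ is the total weight in $B$ of the partial patterns with signature $\alpha$.
- $U^d_B(\alpha)$ is the same sum, restricted to the partial patterns whose vertex set is light on *no* cut of $B$ in direction $d$.

For a cut $\sigma$ of $B$, let $B'_\sigma$ be the box to the left of or below $\sigma$, and let $B''_\sigma$ be the other box.

**Lemma 8.** *For every box $B$ and direction $d$,*
$$A_B=U^d_B+\sum_\sigma U^d_{B'_\sigma}*_\sigma A_{B''_\sigma},\tag{1}$$
*where $\sigma$ ranges over the cuts of $B$ in direction $d$. If $B$ is not atomic and $d$ is its main direction, then $U^d_B=0$.*

*Proof.* The second claim is Lemma 4. For the first, assume that $d$ is vertical, and fix an admissible signature $\alpha$ of $B$. We classify the partial patterns $H$ with signature $\alpha$ by the leftmost vertical cut $\sigma$ on which $V(H)$ is light. Those with no such cut give the term $U^d_B(\alpha)$.

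Let $H$ be in the class of $\sigma$, and split it into $H'$ and $H''$ as in Lemma 7. Each side of $B'_\sigma$ or $B''_\sigma$ is either $\sigma$ or is contained in a side of $B$. By Lemma 3, both $H'$ and $H''$ are admissible. The vertical cuts of $B'_\sigma$ are exactly the vertical cuts of $B$ to the left of $\sigma$, and each of them meets the same squares of $H'$ as of $H$. Hence $V(H')$ is light on none of them.

Conversely, let $H'$ and $H''$ be admissible, with compatible signatures that merge into $\alpha$. Suppose that $V(H')$ is light on no vertical cut of $B'_\sigma$. Since $\sigma$ is a side of $B'_\sigma$, the vertex set of $H'\cup H''$ is light on $\sigma$. It is light on no vertical cut further to the left. So $H'\cup H''$ is in the class of $\sigma$.

By Lemma 7, the total weight of this class is $(U^d_{B'_\sigma}*_\sigma A_{B''_\sigma})(\alpha)$. ∎

**Algorithm 1.** Process the boxes in order of increasing number of atomic boxes that they contain.

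- Suppose that $B$ is atomic. It contains exactly one point whose two coordinates are marked. Every square that meets $B$ contains this point, and no other point of $B$ can be a contact point. So at most four vertices and one edge are available. Compute $A_B$ by listing all partial patterns, and set $U^d_B=A_B$ for both directions.
- Suppose that $B$ is not atomic.
  1. Set $U^d_B=0$ for the main direction $d$, and compute $A_B$ from (1).
  2. For the other direction $d$, solve (1) for $U^d_B$.

**Theorem 9.** *Given an $n$-vertex graph with a square representation of polynomial bit length and a scheme of order $\mu$, all values $Z(k,m,c)$ for a given $k$ can be computed in $\mu^{O(\sqrt k)}(nb)^{O(1)}$ time. The cost version can be solved within the same time.*

*Proof.* The sum in (1) involves only boxes processed before $B$. So Algorithm 1 computes all tables correctly, by Lemma 8 and induction.

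Let $B_0$ be the box bounded by the four outermost walls. No square meets $\partial B_0$. Hence the partial patterns in $B_0$ are exactly the patterns, with their full weights, and
$$Z(k,m,c)=A_{B_0}(\emptyset,\emptyset,\emptyset,k,m,c).$$

The algorithm evaluates polynomially many products $*_\sigma$. Each table entry is a sum of at most $2^n(\mu+1)^{n^2}$ weights, each with $O(n^2b)$ bits. Thus all numbers have bit length polynomial in $n$, $b$, and $\log\mu$, and the time bound follows.

For the cost version, let $A_B(\alpha)$ be the minimum cost in $B$ of a partial pattern with signature $\alpha$. Define $*_\sigma$ with minimum and sum in place of sum and product. For every non-atomic box,
$$A_B=\min_\sigma\ A_{B'_\sigma}*_\sigma A_{B''_\sigma},$$
where $\sigma$ ranges over the cuts in the main direction. Indeed, by Lemma 7, every finite value on the right is the cost of a partial pattern with the required signature. By Lemmas 3 and 4, an optimal partial pattern splits along one of these cuts into two admissible ones. An optimal pattern is recovered by backtracking. ∎

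## 4 From Square Representations to General Planar Graphs

In this section, we show that subdividing every edge of a planar graph once yields a graph with a square representation. We then transfer the scheme to the subdivision.

We use the following theorem. For a function $r$ on the vertices of a graph, the *$r$-length* of a path is the sum of $r$ over its vertices, ends included.

**Theorem 10** (Schramm [18]). *Let $D$ be a triangulation of a closed disk. Let its boundary cycle be split into paths $\Gamma_1,\dots,\Gamma_4$ in cyclic order, each with at least one edge. Let $r\ge0$ be the unique function that minimizes $\sum_vr(v)^2$ subject to every path from $\Gamma_1$ to $\Gamma_3$ having $r$-length at least $1$. Let $x(v)$ and $y(v)$ be the minimum $r$-lengths of paths to $v$ from $\Gamma_2$ and from $\Gamma_1$, respectively. Then the squares*
$$Q_v=[x(v)-r(v),\,x(v)]\times[y(v)-r(v),\,y(v)],$$
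*some of which may be single points, tile a rectangle $R$ of positive area. The squares of adjacent vertices intersect. The squares of the vertices of $\Gamma_1,\Gamma_2,\Gamma_3,\Gamma_4$ meet the bottom, left, top, and right side of $R$, respectively.*

Squares that degenerate to points are caused by short separating cycles; see [13, 18]. We avoid them as follows.

Let $G$ be planar. Extend it to a plane triangulation, adding vertices only if $G$ has fewer than four. Inside one face, add a new vertex adjacent to two vertices of that face. Then subdivide every edge once, and call the result $S^+$. This graph is 2-connected and has no cycle of length less than six. One face is bounded by a cycle of length eight, and all others by cycles of length six.

Inside each face $c_1\dots c_\ell$ of $S^+$, add a *ring* $d_1\dots d_\ell$, which is a cycle. Join each $d_i$ to $c_i$ and $c_{i+1}$, with indices modulo $\ell$. Finally, add a *center* adjacent to the whole ring. The result is a simple plane triangulation $T$.

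**Lemma 11.** *The triangulation $T$ is 5-connected.*

*Proof.* We use the standard fact that, in a simple plane triangulation, an inclusion-minimal separating set induces a cycle with vertices on both sides. So it suffices to show that every chordless cycle $C$ of length at most four bounds a face. Such a cycle is not contained in $S^+$.

Suppose that $C$ contains a center $o$. If the two neighbors of $o$ on $C$ are adjacent, then $C$ bounds a face. Otherwise they are non-consecutive ring vertices, and the fourth vertex $y$ of $C$ is adjacent to both. Each $c_i$ is adjacent to only two vertices of this ring, and these are consecutive. So $y$ lies on the ring, and $oy$ is a chord, a contradiction.

Suppose now that $C$ contains no center. Then it contains a ring vertex $d_i$. The neighbors of $d_i$ other than the center induce the path $d_{i-1},c_i,c_{i+1},d_{i+1}$. If the two neighbors of $d_i$ on $C$ are adjacent, then $C$ bounds a face.

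Otherwise, by symmetry, one of them is $d_{i-1}$ and the other is $c_{i+1}$ or $d_{i+1}$. The fourth vertex of $C$ is adjacent to $d_{i-1}$ and not to $d_i$, so it is $c_{i-1}$ or $d_{i-2}$. Neither of these is adjacent to $c_{i+1}$ or $d_{i+1}$, because $\ell\ge6$ and $S^+$ has no triangle. This is again a contradiction. ∎

**Lemma 12.** *Let $S$ be obtained from a planar graph $G$ by subdividing each edge once. A square representation of $S$ can be computed in polynomial time.*

*Proof.* Let $o$ be the center of the face of $S^+$ of length eight. Then $D=T-o$ is a triangulated disk that contains $S$ and is bounded by a ring of length eight. Split this ring into four paths $\Gamma_1,\dots,\Gamma_4$ with three vertices each, and apply Theorem 10.

*Computing the squares.* Introduce a variable $q(v)$ for each vertex. Minimize $\sum_vr(v)^2$ subject to $r\ge0$ and
$$q(v)\le r(v)\ \ (v\in\Gamma_1),\qquad q(v)\le q(u)+r(v)\ \ (u,v\text{ adjacent}),\qquad q(v)\ge1\ \ (v\in\Gamma_3).$$
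A function $r\ge0$ extends to a feasible solution exactly when every path from $\Gamma_1$ to $\Gamma_3$ has $r$-length at least $1$. A convex quadratic program with rational data that attains its minimum has a rational optimal solution, which can be computed exactly in polynomial time [12]. This gives $r$. Shortest-path computations then give $x$ and $y$.

*No square is a point.* Suppose that some square equals $\{z\}$. Let $X$ be the set of vertices whose square is $\{z\}$. Let $W$ be the set of vertices whose squares have positive size and contain $z$. All neighbors of $X$ in $D$ lie in $X\cup W$.

If $z$ is in the interior of $R$, then $|W|\le4$ and $X$ contains no boundary vertex of $D$. So $W$ separates $X$ from $o$ in $T$, contrary to Lemma 11.

If $z$ is on the boundary of $R$, then $|W|\le2$. Some side of $R$ misses $z$. The corresponding path $\Gamma_i$ is disjoint from $X$, and one of its three vertices is not in $W$. So $W\cup\{o\}$ separates that vertex from $X$, again contrary to Lemma 11.

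*Contact points.* Let $e=uv$ be an edge of $S$. The set $Q_u\cap Q_v$ is a segment or a point. If it is a segment of positive length, let $z_e$ be its midpoint. Then $Q_u\cup Q_v$ covers a neighborhood of $z_e$, so no other square contains $z_e$.

If $Q_u\cap Q_v$ is a point, let $z_e$ be this point. The edge $e$ lies in two triangles of $D$, whose third vertices $d$ and $d'$ are distinct ring vertices. Pairwise intersecting axis-parallel squares have a common point, so both $Q_d$ and $Q_{d'}$ contain $z_e$. No fifth square can contain $z_e$, and $d,d'\notin V(S)$.

Keeping only the squares of the vertices of $S$ gives the representation. ∎

We can now state the general result.

**Theorem 13.** *Given an $n$-vertex planar graph $G$ with a scheme of order $\mu$, all values $Z(k,m,c)$ for a given $k$ can be computed deterministically in $\mu^{O(\sqrt k)}(nb)^{O(1)}$ time. The cost version can be solved within the same time.*

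*Proof.* Let $S$ be as in Lemma 12, and let $x_e$ be the vertex that subdivides the edge $e=uv$. We define a scheme on $S$. The original vertices keep their monoids and functions.

Let $L_e$ consist of the modes of $e$ and two further elements $0$ and $\bot$. Make $L_e$ a monoid in which $0$ is neutral and any two nonzero elements add up to $\bot$. Give $x_e$ the monoid $L_e\times L_e$. Let $\varphi_{x_e}$ be $1$ on the pairs $(\lambda,\lambda)$ with $\lambda$ a mode of $e$, and $0$ elsewhere.

Each mode $\lambda$ of $e$ gives one mode to each half of $e$.

- The mode of $ux_e$ is solid and has the weight of $\lambda$. It contributes $(\lambda,0)$ to $x_e$, and to $u$ the same element as $\lambda$.
- The mode of $x_ev$ has weight $1$, and it is solid exactly when $\lambda$ is. It contributes $(0,\lambda)$ to $x_e$, and to $v$ the same element as $\lambda$.

This scheme has order $(\mu+2)^2$. In a pattern of nonzero weight, each vertex $x_e$ comes with both its edges, and their modes arise from the same $\lambda$. So the patterns of $S$ of nonzero weight are exactly the subdivisions of the patterns of $G$ of nonzero weight. Subdivision preserves the weight and the number of clusters. Hence
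$$Z_G(k,m,c)=Z_S(k+m,\,2m,\,c).$$
By planarity, $Z_G(k,m,c)=0$ unless $m\le3k$. We may therefore apply Theorem 9 to $S$, once for each $m$, with at most $4k$ pattern vertices.

For the cost version, replace the new weights $1$ and $0$ by the costs $0$ and $\infty$. ∎

**Proof of Theorem 1.** We may assume $k\ge3$. Let $G$ be the underlying graph of the digraph. Give each vertex the monoid $\{0,1,2\}^2$, with coordinatewise addition truncated at $2$. Each arc from $u$ to $v$ gives the edge $uv$ a solid mode of weight $1$, which contributes $(1,0)$ to $u$ and $(0,1)$ to $v$. Let $\varphi_v$ be $1$ on $\{0,1\}^2$ and $0$ elsewhere.

The patterns of nonzero weight are the subdigraphs without opposite arcs in which all in-degrees and out-degrees are at most one. So $Z(k,k-1,1)$ counts the directed paths on $k$ vertices, and $Z(k,k,1)$ counts the directed cycles on $k$ vertices. The order of the scheme is constant, so Theorem 13 gives the time bound.

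For the weighted problems, use the arc weights, or their negatives, as the costs of the modes. Let $\varphi_v$ be $0$ on $\{0,1\}^2$ and $\infty$ elsewhere. ∎

## 5 Problems Related to Counting Paths

In this section, we apply Theorem 13 to other problems. Unless stated otherwise, monoids are trivial, and $\varphi_v$ is $1$ when counting and $0$ when minimizing cost.

**Matchings, induced subgraphs, and trees.** For matchings and independent sets, the next result improves the exponent $\tilde O(\sqrt k)$ of [16]. For Steiner trees, it improves the exponent $O(\sqrt{k\log k})$ obtained in [17] for the unweighted case.

**Corollary 14.** *In an $n$-vertex planar graph, the following can be counted in $2^{O(\sqrt k)}n^{O(1)}$ time: the matchings with $k$ edges, the independent sets with $k$ vertices, and the connected induced subgraphs with $k$ vertices. Given non-negative $b$-bit edge weights, the following can be found in $2^{O(\sqrt k)}(nb)^{O(1)}$ time: a heaviest $k$-vertex subgraph, a lightest $k$-vertex tree, and a lightest Steiner tree among those with at most $k$ edges.*

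*Proof.* Give each edge one solid mode of weight $1$. A graph with $2k$ vertices, $k$ edges, and $k$ components need not be a matching, so we also record degrees. Use the monoid $\{0,1,2\}$ with truncated addition, let each mode contribute $1$ to both ends, and let $\varphi_v$ be the indicator of load $1$. Then $Z(2k,k,k)$ counts the matchings.

For independent sets, give each edge one dashed mode of weight $-1$. The patterns on a vertex set $X$ have total weight $1$ if $X$ is independent, and $0$ otherwise. The answer is $\sum_mZ(k,m,k)$.

For connected induced subgraphs, give each edge a solid mode of weight $1$ and a dashed mode of weight $-1$. Fix $X$ and the set of solid edges. The sum over the choices of dashed edges vanishes unless all edges of $G[X]$ are solid. The answer is $\sum_mZ(k,m,1)$.

For the optimization problems, give each edge one solid mode. For a heaviest subgraph, use the negated weights as costs and minimize over $m$ and $c$. For trees, use the weights as costs, with $m=k-1$ and $c=1$. For Steiner trees, also give each terminal the cost $-L$, where $L$ exceeds the total edge weight, and try all tree sizes up to $k+1$ vertices. The optimum then contains all terminals whenever some tree with at most $k$ edges does. ∎

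**Subgraph isomorphism.** For connected patterns of bounded degree, Fomin et al. [10] obtained the exponent $O(\sqrt k\log^2k)$ for detection, using randomization. We obtain $O(\sqrt k\log k)$ for deterministic counting.

**Corollary 15.** *Let $P$ be a connected graph with $k\ge2$ vertices and maximum degree $\Delta$. The injective homomorphisms from $P$ to an $n$-vertex planar graph can be counted in $2^{O(\sqrt k(\Delta+\log k))}n^{O(1)}$ time.*

*Proof.* Let $E_a$ be the set of edges of $P$ at the vertex $a$. The monoid consists of a neutral element $0$, an absorbing element $\bot$, and the pairs $(a,F)$ with $\emptyset\ne F\subseteq E_a$. The sum of $(a,F)$ and $(a',F')$ is $(a,F\cup F')$ if $a=a'$ and $F\cap F'=\emptyset$, and it is $\bot$ otherwise. Let $\varphi_v$ be $1$ on the pairs $(a,E_a)$ and $0$ elsewhere.

For each ordered pair $(a,a')$ of adjacent vertices of $P$, give each edge $uv$ a solid mode of weight $1$. This mode contributes $(a,\{aa'\})$ to $u$ and $(a',\{aa'\})$ to $v$. The scheme has order at most $k2^\Delta+2$.

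A pattern of nonzero weight is a subgraph $H$ together with a homomorphism $H\to P$ that is bijective on the edges at every vertex. Since $P$ is connected, this homomorphism is surjective when $H$ is nonempty. If $H$ has $k$ vertices, it is therefore an isomorphism. So the answer is $Z(k,|E(P)|,1)$. ∎

**Lattice enumeration.** A *self-avoiding walk* is a simple path in $\mathbb Z^2$ that starts at the origin. A *fixed polyomino* is a connected set of lattice points, considered up to translation. The next result improves the bound of [20] for walks in two dimensions.

**Corollary 16.** *The self-avoiding walks with $n$ steps and the fixed polyominoes with $n$ cells can be counted in $2^{O(\sqrt n)}$ time.*

*Proof.* We work in the grid graph on $\{-n,\dots,n\}^2$. For walks, direct every edge both ways and use the scheme from the proof of Theorem 1. Set $\varphi_v(1,0)=0$ for every $v$ other than the origin, so that only the origin can start a path. The answer is $Z(n+1,n,1)$.

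For polyominoes, use Corollary 14 to count the connected $n$-vertex sets in the grid, and then in the grid without the origin. The difference counts the sets that contain the origin. Each fixed polyomino has exactly $n$ such translates. ∎

## 6 Conclusions

We showed that small paths, cycles, and several other patterns in planar graphs can be counted in $2^{O(\sqrt k)}n^{O(1)}$ time, and that the corresponding weighted path, cycle, and tree problems can be solved as fast. This is the bound previously known for undirected, unweighted paths. The algorithm never needs a short separator of the input graph. It only needs every cut to meet the solution in one of few predictable sets.

Three questions remain open. First, we made no attempt to reduce the polynomial factor, and it would be interesting to combine the exponent $O(\sqrt k)$ with the subcubic dependency of [2]. Second, square representations are specific to the plane, and we do not know whether the logarithmic factors in [14] can be removed for minor-free graphs. Third, we do not know whether the factor $\log k$ in Corollary 15 is necessary.
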